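\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sd}{\mathbb{S}^d}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lema}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Regularity and rates in multiscale homogenization]{$C^{1,1}$ regularity for Bellman equations without separation of scales, and rates of convergence in quasi-periodic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider convex, uniformly elliptic equations $F(D^2u,\omega+Mx)=f$, where $F$ is H\"older continuous on the torus $\T^m$ and $M$ is an arbitrary frequency matrix. We first prove an interior $C^{1,1}$ estimate whose constant does not depend on $M$. It applies to Bellman equations oscillating at scales $\eps_1,\dots,\eps_n$ with no separation between the scales, and to quasi-periodic equations with no Diophantine condition. This answers, for equations in nondivergence form, the question of stable endpoint regularity raised by Niu and Zhuge in divergence form. The main step is to show that the effective operators given by the discounted cell problem are H\"older continuous in the phase $\omega$, uniformly in $M$. We then deduce an explicit rate of convergence in quasi-periodic homogenization, valid for every ergodic frequency matrix and algebraic for Diophantine ones.
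\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity of solutions of Bellman equations whose coefficients oscillate at several scales,
\begin{equation}\label{eq:bellman}
\sup_{\theta\in\Theta}\Big\{\tr\Big(a^\theta\big(x,\tfrac{x}{\eps_1},\dots,\tfrac{x}{\eps_n}\big)D^2u\Big)+\ell^\theta\big(x,\tfrac{x}{\eps_1},\dots,\tfrac{x}{\eps_n}\big)\Big\}=f\quad\text{in }B_1\subset\R^d.
\end{equation}
The matrices $a^\theta$ are uniformly elliptic. The coefficients $a^\theta,\ell^\theta$ are periodic in each of the last $n$ variables, and bounded in $C^\alpha$ uniformly in the control $\theta$. The scales $\eps_1,\dots,\eps_n>0$ are arbitrary. Once the slow variable is made periodic, \eqref{eq:bellman} is a special case of
\begin{equation}\label{eq:main}
F(D^2u,\omega+Mx)=f\quad\text{in }B_1,
\end{equation}
where $F(X,\omega)$ is convex and uniformly elliptic in $X$, the \emph{phase} $\omega$ belongs to $\T^m$, and $M\in\R^{m\times d}$ is the \emph{frequency matrix}.

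With one periodic scale, solutions are bounded in $C^{1,1}$ independently of that scale \cite{AL89,KL22}, and no better uniform regularity is possible. Niu and Zhuge \cite{NZ23} asked whether endpoint estimates of this kind are \emph{stable}, that is, independent of several scales and of their ratios. They posed the question for linear equations in divergence form, where the endpoint is the Lipschitz estimate. In nondivergence form it has, as far as we know, remained open even for the linear equation $\tr(a(x/\eps_1,x/\eps_2)D^2u)=0$. We answer it affirmatively for all convex equations.

There are two difficulties. The first is that no single effective equation describes \eqref{eq:main}. Near-resonances between the rows of $M$ create new slow variables, and the averaged behavior may change at infinitely many scales. The second is specific to nondivergence form. In divergence form, the energy inequality shows that a perturbation of the coefficients of size $\delta$ changes the solution by $O(\delta)$, whatever the microstructure. For \eqref{eq:main}, the corresponding error is $\delta|D^2u|$, which involves the quantity to be estimated. Ellipticity alone does not control it: with measurable coefficients, uniqueness fails \cite{N97}, and so does the $W^{1,1}$ estimate \cite{LST26}.

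We start from an idea of Ciomaga, Rodr\'iguez-Paredes and Topp \cite{CRT26}, who study nonlocal Bellman equations with one periodic scale. Their effective operator is a supremum over an implicitly defined set of Mather measures, which moves with the slow variable. They show that it suffices to know that this motion is H\"older continuous, and they obtain the continuity by using a regular corrector at one point as an approximate corrector at another. Schauder theory then makes the effective solution classical, so that it can serve as a test function together with discounted correctors.

We apply this idea with the whole phase $\omega$ as the slow variable, and with a discounted effective operator $F_M(X,\omega)$ in place of the effective Hamiltonian. The regularity of correctors is now unknown, so the argument becomes a loop: Hessian bounds give H\"older continuity of $F_M$ in $\omega$, and H\"older continuity gives Hessian bounds. Two observations close this loop. First, if the Hessians are bounded by $h$, then only $O(\log h)$ scales escape the quantitative estimates. As a result, any common modulus of continuity for the operators $F_M$ improves itself to a H\"older modulus. Second, such a modulus can be obtained by induction on $m$, by averaging out the fastest subtorus.

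This gives our main result, Theorem~\ref{thm:main}:
\[
\|D^2u\|_{L^\infty(B_{1/2})}\le C\big(1+\|u\|_{L^\infty(B_1)}+\|f\|_{C^\alpha(B_1)}\big),\qquad C\text{ independent of }M.
\]
Theorem~\ref{thm:eff} is the uniform H\"older continuity of $F_M$. Theorem~\ref{thm:rate} is a rate of convergence, expressed through the speed at which the orbits fill the torus. We treat only interior estimates, the constant $C$ comes from a compactness argument, and we do not claim that the rate is optimal.

\subsection{Related literature}
Uniform estimates in periodic homogenization originate with Avellaneda and Lin \cite{AL87,AL89}. Kim and Lee \cite{KL22} proved interior and boundary $C^{1,1}$ estimates for fully nonlinear equations with one periodic scale. The method of deducing regularity from an approximation at every scale goes back to Caffarelli \cite{C89}. It was developed in homogenization by Armstrong and Smart \cite{AS16}; see Armstrong and Lin \cite{ArL17} for nondivergence form in random media.

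In divergence form, Lipschitz estimates were proved under a quantitative almost periodicity condition by Armstrong and Shen \cite{ASh16}. For several periodic scales they were proved under separation conditions by Niu, Shen and Xu \cite{NSX20}, Niu, Xu and Zhuge \cite{NXZ25}, and Shen, Xu and Zhuge \cite{SXZ26}. For arbitrary scales, Niu and Zhuge obtained $C^\gamma$ estimates for all $\gamma<1$ \cite{NZ23} and $W^{1,p}$ estimates for all $p<\infty$ \cite{NZ24}. The endpoint question is taken up in the recent preprint of Niu, Wang, Xu and Zhuge \cite{NWXZ26} on arbitrary frequencies. Our induction on $m$ is modeled on the scale reduction of \cite{NZ23}. We claim nothing new in divergence form.

For fully nonlinear equations, qualitative homogenization is known in periodic \cite{E92}, almost periodic \cite{LS05} and stationary ergodic media \cite{CSW05}, and for separated scales \cite{ABM07}. Camilli and Marchi obtained rates for convex equations with one periodic scale \cite{CM09} and with separated scales \cite{CM11}. Marchi \cite{M14} studied the dependence of the periodic ergodic constant on the coefficients. Caffarelli and Souganidis \cite{CS10} obtained, without convexity, a rate in almost periodic media that depends on the particular equation. We know of no earlier explicit rate for quasi-periodic Bellman equations with H\"older coefficients.

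\smallskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:results} gives the notation, the assumptions and the main results. Section~\ref{sec:cell} introduces the discounted correctors. Section~\ref{sec:apriori} proves a $C^{1,1}$ estimate in terms of the modulus of continuity of the effective operators, and shows that this modulus improves itself. Section~\ref{sec:holder} establishes the modulus and proves the regularity theorems. Section~\ref{sec:rates} proves the rate of convergence. The Appendix contains two elementary lemmas.

\section{Assumptions and main results}\label{sec:results}

\subsection{Notations}\

\smallskip
\noindent\textbf{Euclidean space and torus.} $B_r(x)$ is the open ball in $\R^d$, $B_r:=B_r(0)$, and $\langle x\rangle:=(1+|x|^2)^{1/2}$. The distance on $\T^m=\R^m/\Z^m$ is written $|\omega-\omega'|$. The torus $\T^0$ is a point.

\smallskip
\noindent\textbf{Pucci extremal operators.} $\Sd$ is the space of symmetric $d\times d$ matrices. All matrices carry the operator norm. For fixed $0<\Lambda_0\le\Lambda$, we denote by $\PP^+(X)$ and $\PP^-(X)$ the maximum and the minimum of $\tr(aX)$ over $\Lambda_0I\le a\le\Lambda I$.

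\smallskip
\noindent\textbf{Constants.} A constant is \emph{universal} if it depends only on $d,m,\Lambda_0,\Lambda$ and on the numbers $\alpha,K$ below. Unless stated otherwise, $C$ denotes a universal constant, which may change from line to line.

\subsection{Regularity estimates for arbitrary frequencies}

\subsection*{Assumptions}
Let $\alpha\in(0,1)$ and $K>0$. We denote by $\FF_m=\FF_m(\alpha,K)$ the class of functions $F:\Sd\times\T^m\to\R$ with the following properties.
\begin{enumerate}[start=0,label=\textup{(F\arabic*)}]
\item\label{F0} \emph{Ellipticity.} $\PP^-(X-Y)\le F(X,\omega)-F(Y,\omega)\le\PP^+(X-Y)$.
\item\label{F1} \emph{Convexity.} The map $X\mapsto F(X,\omega)$ is convex.
\item\label{F2} \emph{H\"older regularity in the phase.} $|F(0,\omega)|\le K$ and
\[
|F(X,\omega)-F(X,\omega')|\le K(1+|X|)\,|\omega-\omega'|^\alpha.
\]
\end{enumerate}
This class is compact for locally uniform convergence. For $t\ge1$, it is stable under the normalization $F\mapsto F^t$, where $F^t(X,\omega):=t^{-1}F(tX,\omega)$.

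\begin{thm}[Uniform $C^{1,1}$ estimate]\label{thm:main}
There is a universal constant $C$ such that, for all $F\in\FF_m$, $M\in\R^{m\times d}$, $\omega\in\T^m$ and $f\in C^\alpha(B_1)$, every bounded viscosity solution of \eqref{eq:main} satisfies
\begin{equation}\label{eq:C11}
\|D^2u\|_{L^\infty(B_{1/2})}\le C\big(1+\|u\|_{L^\infty(B_1)}+\|f\|_{C^\alpha(B_1)}\big).
\end{equation}
\end{thm}

To allow a slow variable $x$, we consider operators $F(X,x,\omega)$ satisfying:
\begin{enumerate}[start=3,label=\textup{(F\arabic*)}]
\item\label{F3} \emph{H\"older regularity in the slow variable.} $F(\cdot,x,\cdot)\in\FF_m$ for every $x$, and
\[
|F(X,x,\omega)-F(X,x',\omega)|\le K(1+|X|)\,|x-x'|^\alpha.
\]
\end{enumerate}

\begin{cor}[Arbitrary scales]\label{cor:multi}
If \ref{F3} holds for $x,x'\in\overline{B_1}$, then \eqref{eq:C11} holds for bounded viscosity solutions of $F(D^2u,x,\omega+Mx)=f$ in $B_1$, with a universal constant. In particular, it holds for \eqref{eq:bellman}, with a constant that depends on $n$ but not on $\eps_1,\dots,\eps_n$.
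\end{cor}

Concave operators are covered by considering $-F(-X,\omega)$. If $F$ is positively homogeneous in $X$, the term $1$ in \eqref{eq:C11} can be removed by scaling. The example $a(x/\eps)u''=1$ shows that $D^2u$ has no uniform modulus of continuity. Convexity cannot simply be dropped, even for $M=0$; see \cite{NV08}.

\subsection{Effective operators and rates of convergence}
For $F\in\FF_m$, $M\in\R^{m\times d}$, $X\in\Sd$ and $\omega\in\T^m$, the \emph{discounted cell problem}
\begin{equation}\label{eq:cell}
w-F(X+D^2w,\omega+Mx)=0\quad\text{in }\R^d
\end{equation}
has a unique bounded classical solution, by Lemma~\ref{lem:whole}. We define the \emph{discounted effective operator} by
\[
F_M(X,\omega):=w(0).
\]
By uniqueness, $w(x)=F_M(X,\omega+Mx)$. Replacing $M$ by $sM$ amounts to averaging over the length $s$. For Bellman operators, $F_M(X,\omega)$ can be read as a supremum of averaged linear operators over discounted occupation measures depending on $\omega$, in the spirit of \cite{IMT17}. We will not need this representation, but it makes the next result the counterpart of the H\"older continuity of the sets of Mather measures in \cite{CRT26}.

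\begin{thm}[Regularity of the effective operators]\label{thm:eff}
There is a universal constant $C$ such that, for all $F\in\FF_m$, $M\in\R^{m\times d}$, $X\in\Sd$ and $\omega,\omega'\in\T^m$, the solution of \eqref{eq:cell} satisfies $\|D^2w\|_{L^\infty(\R^d)}\le C(1+|X|)$, and
\[
|F_M(X,\omega)-F_M(X,\omega')|\le C(1+|X|)\,|\omega-\omega'|^\alpha.
\]
\end{thm}

A matrix $N\in\R^{m\times d}$ is \emph{ergodic} if $N^Tk\ne0$ for all $k\in\Z^m\setminus\{0\}$. Equivalently,
\[
\mathcal D_N(R):=\max_{\xi\in\T^m}\ \min_{|z|\le R}|\xi-Nz|\longrightarrow0\quad\text{as }R\to\infty.
\]

\begin{thm}[Rate of convergence]\label{thm:rate}
Assume \ref{F3} for $x,x'\in\R^d$, and let $N$ be ergodic. Then the limit $\overline F(X,x):=\lim_{s\to\infty}\big(F(\cdot,x,\cdot)\big)_{sN}(X,\omega)$ exists and does not depend on $\omega$. The equations
\[
u^\eps-F\big(D^2u^\eps,x,\omega+\tfrac{Nx}{\eps}\big)=0,\qquad u-\overline F(D^2u,x)=0\qquad\text{in }\R^d
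\]
have unique bounded classical solutions, and there are universal constants $C,\beta>0$ such that
\begin{equation}\label{eq:rate}
\|u^\eps-u\|_{L^\infty(\R^d)}\le C\inf_{R>0}\big\{\mathcal D_N(R)^\alpha+(\eps R)^{\beta/3}\big\}.
\end{equation}
In particular, if $|N^Tk|\ge c|k|^{-\tau}$ for some $c,\tau>0$ and all $k\in\Z^m\setminus\{0\}$, then the error is $O(\eps^{\alpha_*})$ as $\eps\to0$, with $\alpha_*=\min\{\alpha/(2m+2\tau),\beta/6\}$.
\end{thm}

\section{Discounted correctors and effective operators}\label{sec:cell}

\subsection{Classical estimates}
We fix $\beta\in(0,\alpha]$, depending only on $d,\Lambda_0,\Lambda,\alpha$, so small that the following results hold. See \cite[Chapters 4, 6 and 8]{CC95}.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item\label{R1} \emph{Krylov--Safonov.} If $\PP^-(D^2u)\le A$ and $\PP^+(D^2u)\ge-A$ in $B_1$, then $\|u\|_{C^\beta(\overline{B_{1/2}})}\le C(\|u\|_\infty+A)$. If also $u\in C(\overline{B_1})$, then $\|u\|_{C^{\beta/2}(\overline{B_1})}\le C(\|u\|_{C^\beta(\partial B_1)}+A)$.
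\item\label{R2} \emph{Evans--Krylov.} If $G:\Sd\to\R$ satisfies \ref{F0} and \ref{F1}, and $G(D^2u)=0$ in $B_1$, then $\|u\|_{C^{2,\beta}(\overline{B_{1/2}})}\le C\|u\|_\infty$. The usual extra term $|G(0)|$ is at most $C\|u\|_\infty$, as one sees by touching $u$ with paraboloids.
\item\label{R3} \emph{Schauder.} Let $G(X,x)$ satisfy \ref{F0} and \ref{F1} in $X$, with $|G(0,x)|\le L$ and $|G(X,x)-G(X,x')|\le L(1+|X|)|x-x'|^\beta$. If $G(D^2u,x)=f$ in $B_1$ in the viscosity sense, then
\[
\|u\|_{C^{2,\beta}(\overline{B_{1/2}})}\le C_L\big(1+\|u\|_\infty+\|f\|_{C^\beta(B_1)}\big).
\]
\end{enumerate}
By \ref{R3}, viscosity solutions of \eqref{eq:main} are classical, with bounds that depend a priori on $|M|$.

\begin{lema}\label{lem:whole}
Let $G$ be as in \ref{R3}, for $x,x'\in\R^d$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $u,v\in C^2(\R^d)$ are bounded, $a\in\R$, and $u-G(D^2u,x)\le v-G(D^2v,x)+a$ in $\R^d$, then $u\le v+a$.
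\item The equation $u-G(D^2u,x)=0$ has a unique bounded classical solution in $\R^d$. With $A:=\sup|G(0,\cdot)|$, it satisfies $|u|\le A$, $\|u\|_{C^\beta(\R^d)}\le CA$ and $\|u\|_{C^{2,\beta}(\R^d)}\le C_L$.
\end{enumerate}
\end{lema}

\begin{proof}
At a maximum point of $u-v-b\langle x\rangle$, with $b>0$, we have $D^2u\le D^2v+bI$. Hence $u-v\le a+d\Lambda b$ at that point, and (i) follows as $b\to0$.

For (ii), the Dirichlet problem in $B_R$ with zero boundary values has a viscosity solution \cite{CKLS99}. The constants $\pm A$ are barriers. We apply \ref{R1}, then \ref{R3} with $f=u$, and let $R\to\infty$. Uniqueness follows from (i).
\end{proof}

\subsection{Properties of the effective operators}
For $s>0$, the \emph{corrector at length $s$} is $\chi_s(x):=s^2F_{sM}(X,\omega+Mx)$. Rescaling \eqref{eq:cell} gives
\begin{equation}\label{eq:corrector}
F(X+D^2\chi_s,\omega+Mx)=F_{sM}(X,\omega+Mx),\qquad|\chi_s|\le s^2(K+d\Lambda|X|).
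\end{equation}

\begin{lema}\label{lem:prop}
Let $F,\widetilde F\in\FF_m$ and $M\in\R^{m\times d}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $F_M$ satisfies \ref{F0} and \ref{F1}, and $(F^t)_M=(F_M)^t$. Moreover, $|F_M(X,\omega)|\le K+d\Lambda|X|$ and
\begin{equation}\label{eq:leaf}
|F_M(X,\omega+Mx)-F_M(X,\omega)|\le C(1+|X|)\,|x|^\beta.
\end{equation}
\item The map $(F,M,X,\omega)\mapsto F_M(X,\omega)$ is continuous.
\item If $w$ solves \eqref{eq:cell}, then
\[
|F_M(X,\omega)-\widetilde F_M(X,\omega')|\le\sup_{x\in\R^d}\big|F(X+D^2w,\omega+Mx)-\widetilde F(X+D^2w,\omega'+Mx)\big|.
\]
\item For all $s,s_0>0$ and $c\in\R$,
\[
|F_{sM}(X,\omega)-c|\le\sup_{x\in\R^d}|F_{s_0M}(X,\omega+Mx)-c|+C(1+|X|)\,s_0^2/s^2.
\]
\end{enumerate}
\end{lema}

\begin{proof}
(i). Let $w_X$ and $w_Y$ solve \eqref{eq:cell} for $X$ and $Y$. The functions $w_Y+\PP^-(X-Y)$ and $w_Y+\PP^+(X-Y)$ are a sub- and a supersolution of the problem for $X$, which gives \ref{F0}. A convex combination of $w_X$ and $w_Y$ is a supersolution for the same combination of $X$ and $Y$, which gives \ref{F1}. The remaining claims follow from Lemma~\ref{lem:whole}(ii).

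(ii). Along a convergent sequence of data, the solutions are bounded in $C^{2,\beta}(\R^d)$. Every locally uniform limit is the unique solution of the limiting problem.

(iii). Insert $w$ in the cell problem for $\widetilde F$ at $\omega'$, and apply Lemma~\ref{lem:whole}(i).

(iv). By \eqref{eq:corrector}, $z(y):=c+s^{-2}\chi_{s_0}(sy)$ satisfies
\[
z-F(X+D^2z,\omega+sMy)=c-F_{s_0M}(X,\omega+sMy)+s^{-2}\chi_{s_0}(sy).
\]
We apply Lemma~\ref{lem:whole}(i) and evaluate at $y=0$.
\end{proof}

The next lemma is the quantitative perturbed test function argument of \cite{E92,CM09}, as used in \cite{CRT26}. It requires no bound on the derivatives of the corrector.

\begin{lema}[Perturbed test functions]\label{lem:touch}
Let $F\in\FF_m$, $s,\rho>0$ and $u,\varphi\in C^2(\overline{B_\rho(\hat x)})$. Assume that $u-\varphi$ attains its maximum at $\hat x$, and set $X:=D^2\varphi(\hat x)$. Then there is $\tilde x\in B_\rho(\hat x)$ such that
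\[
F(D^2u(\tilde x),\omega+M\tilde x)\le F_{sM}(X,\omega+M\tilde x)+C(1+|X|)\frac{s^2}{\rho^2}+C\sup_{B_\rho(\hat x)}|D^2\varphi-X|.
\]
At a minimum point, the opposite inequality holds, with the error terms subtracted.
\end{lema}

\begin{proof}
Let $A:=s^2(K+d\Lambda|X|)$ and $\kappa:=3A/\rho^2$. Since $|\chi_s|\le A$, the function $u-\varphi-\chi_s-\kappa|x-\hat x|^2$ is larger at $\hat x$ than anywhere on $\partial B_\rho(\hat x)$. It therefore has an interior maximum point $\tilde x$, at which
\[
D^2u\le X+D^2\chi_s+(D^2\varphi-X)+2\kappa I.
\]
The claim follows from \ref{F0} and \eqref{eq:corrector}. The case of a minimum is symmetric.
\end{proof}

\section{A priori $C^{1,1}$ estimates}\label{sec:apriori}

For $F\in\FF_m$ and $M\in\R^{m\times d}$, we set
\[
\varpi_{F,M}(t):=\sup\Big\{\frac{|F_{sM}(X,\omega)-F_{sM}(X,\omega')|}{1+|X|}\ :\ 0<s\le1,\ X\in\Sd,\ |\omega-\omega'|\le t\Big\}.
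\]
This function is nondecreasing and bounded by a universal constant. We also have $\varpi_{F^t,sM}\le\varpi_{F,M}$ for $t\ge1$ and $0<s\le1$. In this section we bound Hessians in terms of $\varpi_{F,M}$, and then $\varpi_{F,M}$ in terms of Hessians. We write $\gamma:=\beta^2/24$.

\subsection{Approximation at one scale}

\begin{lema}\label{lem:approx}
Let $F\in\FF_m$, and let $u$ solve \eqref{eq:main} classically, with $|u|\le1$ and $|f|\le1$. Let $0<s\le\delta$, and assume that
\begin{equation}\label{eq:flat}
|F_{sM}(X,\omega+My)-F_{sM}(X,\omega)|\le\delta(1+|X|)\qquad\text{for all }X\in\Sd,\ |y|\le1.
\end{equation}
Let $v$ solve $F_{sM}(D^2v,\omega)=f(0)$ in $B_{1/2}$, with $v=u$ on $\partial B_{1/2}$. Then
\[
\|u-v\|_{L^\infty(B_{1/2})}\le C\big(\delta^\gamma+\osc_{B_1}f\big).
\]
\end{lema}

\begin{proof}
By \ref{R1}, $u$ and $v$ are bounded in $C^{\beta/2}(\overline{B_{1/2}})$ by a universal constant. We may therefore assume that $\delta$ is universally small. Set $\tau:=\delta^{\beta/12}$ and $\rho:=\delta^{1/2}\le\tau$. By \ref{R1} and \ref{R2},
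\[
|u-v|\le C\tau^{\beta/2}\ \text{ in }\overline{B_{1/2}}\setminus B_{1/2-2\tau},\qquad\|D^2v\|_{L^\infty(B_{1/2-\tau})}+\tau^\beta[D^2v]_{C^\beta(B_{1/2-\tau})}\le C\tau^{-2}.
\]

For $a>0$, let $\varphi:=v+a(\frac14-|x|^2)$. Suppose that the maximum of $u-\varphi$ over $\overline{B_{1/2}}$ is attained at a point $\hat x\in B_{1/2-2\tau}$. Then $X=D^2v(\hat x)-2aI$ satisfies $1+|X|\le C(\tau^{-2}+a)$. Since $s^2/\rho^2\le\delta$, Lemma~\ref{lem:touch} and \eqref{eq:flat} give
\[
f(\tilde x)\le F_{sM}(X,\omega)+C\delta(\tau^{-2}+a)+C\rho^\beta\tau^{-2-\beta}.
\]
By ellipticity, $F_{sM}(X,\omega)\le f(0)-2d\Lambda_0a$. As $\delta$ is small, the term $C\delta a$ can be absorbed, and we obtain
\[
a\le C\big(\osc f+\delta^{\beta/2}\tau^{-3}\big)=C\big(\osc f+\delta^{\beta/4}\big).
\]

Now choose $a$ equal to twice the right-hand side. The maximum must then be attained outside $B_{1/2-2\tau}$, so that $u-v\le C\tau^{\beta/2}+a/4$ in $B_{1/2}$. Since $\tau^{\beta/2}=\delta^\gamma$, this is the upper bound. The lower bound is proved in the same way.
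\end{proof}

\subsection{Iteration over all scales}
For $r>0$, let $\eta_M(r)$ be the smallest $\eta\in[0,1]$ with the following property:
\begin{equation}\label{eq:eta}
\text{for every }y\in\overline{B_r}\text{ there is }z\in\overline{B_{\eta r}}\text{ such that }|My-Mz|\le\eta\text{ in }\T^m.
\end{equation}
When $\eta_M(r)$ is small, every phase seen in $B_r$ is almost seen in a much smaller ball. Lemma~\ref{lem:count} shows that, for every $M$, the inequality $\eta_M(r)>t$ holds for at most $C\log(1/t)$ dyadic radii $r$.

\begin{prop}[A priori $C^{1,1}$ estimate]\label{prop:apriori}
Let $F\in\FF_m$, $M\in\R^{m\times d}$, and $\Sigma:=\sum_{j\ge0}\varpi_{F,M}(2^{-j})^\gamma$. Every bounded solution of \eqref{eq:main} with $f\in C^\beta(B_1)$ satisfies
\[
\|D^2u\|_{L^\infty(B_{1/2})}\le Ce^{C\Sigma}\big(1+\|u\|_{L^\infty(B_1)}+\|f\|_{C^\beta(B_1)}\big).
\]
\end{prop}

\begin{proof}
The iteration is of the type used in \cite{C89,AS16,ASh16}. The approximating operator changes from one scale to the next, but only its convexity and ellipticity are used.

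\smallskip
\emph{Step 1 (Normalization).}
Replacing $(u,f,F)$ by $(u/t,f/t,F^t)$, we may assume that $|u|\le1$ and $\|f\|_{C^\beta}\le1$. After a translation, which only changes $\omega$, it suffices to bound $|D^2u(0)|$ for a solution defined near $\overline{B_{1/2}}$.

Let $\vartheta\le1/4$ be a universal power of $1/2$, to be chosen. Set
\[
r_k:=\vartheta^k/2,\qquad\eta_k:=\max\{\eta_M(r_k),r_k\}.
\]
We construct polynomials $P_k$ of degree at most two, starting from $P_0=0$, and write
\[
E_k:=r_k^{-2}\|u-P_k\|_{L^\infty(B_{r_k})},\qquad T_k:=1+|D^2P_k|+E_k.
\]

\smallskip
\emph{Step 2 (Approximation at the scale $r_k$).}
Let $l_k$ be the affine part of $P_k$. The function $u_k(y):=(u-l_k)(r_ky)/(T_kr_k^2)$ is bounded by $1$ in $B_1$ and solves
\[
F^{T_k}(D^2u_k,\omega+M'y)=f(r_ky)/T_k,\qquad M':=r_kM.
\]
Take $s:=\eta_k^{1/2}$. For $|y|\le1$, property \eqref{eq:eta} gives $z$ with $|z|\le\eta_k$ and $|M'y-M'z|\le\eta_k$ in $\T^m$. We pass from the phase $\omega+M'y$ to $\omega+M'z$ using $\varpi_{F,M}$. We then pass to $\omega$ using \eqref{eq:leaf}, for the frequency $sM'$ at the point $z/s$. This shows that \eqref{eq:flat} holds for $(F^{T_k},M')$, with
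\[
\delta_k:=\varpi_{F,M}(\eta_k)+C\eta_k^{\beta/2}\ge s.
\]
We apply Lemma~\ref{lem:approx} and scale back. This gives a solution $v$ of $F_{sM'}(D^2v,\omega)=f(0)$ in $B_{r_k/2}$ such that
\[
\|u-v\|_{L^\infty(B_{r_k/2})}\le Cr_k^2e_k,\qquad e_k:=T_k\delta_k^\gamma+r_k^\beta.
\]

\smallskip
\emph{Step 3 (Decay of the excess).}
The function $v-P_k$ solves a convex equation with constant coefficients, and is bounded by $Cr_k^2(E_k+e_k)$. Let $P_{k+1}$ be the second-order Taylor polynomial of $v$ at $0$. By \ref{R2}, there is a universal $C_1\ge1$ such that
\[
|D^2P_{k+1}-D^2P_k|\le C_1(E_k+e_k),\qquad E_{k+1}\le C_1\vartheta^\beta E_k+C_1\vartheta^{-2}e_k.
\]
Fix $\vartheta$ with $C_1\vartheta^\beta\le1/2$. Then $\Phi_k:=1+|D^2P_k|+2C_1E_k\ge T_k$ satisfies
\[
\Phi_{k+1}\le\Phi_k+Ce_k\le(1+C\delta_k^\gamma)\Phi_k+Cr_k^\beta.
\]
Hence $\sup_k\Phi_k\le C\exp(C\sum_k\delta_k^\gamma)$. For every unit vector $e$,
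\[
r_k^{-2}|u(r_ke)+u(-r_ke)-2u(0)|\le|D^2P_k|+4E_k\le2\Phi_k.
\]
Since $u$ is $C^2$, it follows that $|D^2u(0)|\le2\sup_k\Phi_k$.

\smallskip
\emph{Step 4 (Summation).}
By Lemma~\ref{lem:count}, there is an integer $J=J(m)$ such that $\#\{k:\eta_k>2^{-j}\}\le Jj$ for every $j\ge0$. Arrange the numbers $\eta_k$ in nonincreasing order. All but the first $Jj$ of them are at most $2^{-j}$. Therefore $\sum_k\psi(\eta_k)\le J\sum_{j\ge0}\psi(2^{-j})$ for every nonnegative, nondecreasing function $\psi$. This gives $\sum_k\delta_k^\gamma\le C(1+\Sigma)$, and the proof is complete.
\end{proof}

\subsection{Self-improvement of the modulus}
Let $h(F,M)$ be the supremum of
\[
\frac{1+\|X+D^2w\|_{L^\infty(\R^d)}}{1+|X|}
\]
over $X\in\Sd$, $\omega\in\T^m$ and $s\in(0,1]$, where $w$ solves \eqref{eq:cell} with frequency $sM$. Clearly $h(F,M)\ge1$. For each $x_0$, the function $u(x):=w(x_0+x)+\frac12x\cdot Xx$ solves an equation of the form \eqref{eq:main}, with frequency $sM$ and $f=w(x_0+\cdot)$. By Lemma~\ref{lem:prop}(i),
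\begin{equation}\label{eq:asu}
\|u\|_{L^\infty(B_1)}+\|f\|_{C^\beta(B_1)}\le C(1+|X|).
\end{equation}
Thus $h(F,M)<\infty$ by \ref{R3}. Lemma~\ref{lem:prop}(iii) and \ref{F2} give
\begin{equation}\label{eq:holder-h}
\varpi_{F,M}(t)\le K\,h(F,M)\,t^\alpha.
\end{equation}

\begin{prop}[Equicontinuity implies bounded Hessians]\label{prop:self}
Let $\mathcal M\subset\R^{m\times d}$ be stable under multiplication by every $s\in(0,1]$. Assume that the family
\[
\big\{F_M(X,\cdot)\ :\ F\in\FF_m,\ M\in\mathcal M,\ |X|\le1\big\}
\]
is equicontinuous on $\T^m$. Then $h$ is bounded on $\FF_m\times\mathcal M$.
\end{prop}

\begin{proof}
For $t=1+|X|$, we have $F_M(X,\omega)/t=(F^t)_M(X/t,\omega)$. Hence, for every $\eps_0>0$, there is $j_0$ such that $\varpi_{F,M}(2^{-j_0})\le\eps_0$ for all $(F,M)\in\FF_m\times\mathcal M$.

Fix such a pair and write $h=h(F,M)$. Proposition~\ref{prop:apriori} and \eqref{eq:asu} give
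\begin{equation}\label{eq:loop}
h\le C_2e^{C_2\Sigma},
\end{equation}
with $C_2$ universal. Let $j_1:=\lceil\alpha^{-1}\log_2h\rceil$, and consider the terms of $\Sigma$. Those with $j<j_0$ contribute at most $Cj_0$. Those with $j_0\le j<j_1$ contribute at most $\eps_0^\gamma j_1$. By \eqref{eq:holder-h}, those with $j\ge j_1$ contribute at most $\sum_{j\ge j_1}(Kh2^{-j\alpha})^\gamma\le C$. For $\eps_0\le1$, we obtain
\[
\Sigma\le C(1+j_0)+\frac{\eps_0^\gamma}{\alpha\log2}\,\log h.
\]
Choose a universal $\eps_0$ with $C_2\eps_0^\gamma\le\frac12\alpha\log2$. Then \eqref{eq:loop} gives $h\le Ce^{Cj_0}h^{1/2}$. Since $h$ is finite, $h\le C^2e^{2Cj_0}$.
\end{proof}

\section{H\"older regularity of the effective operators}\label{sec:holder}

We now verify the hypothesis of Proposition~\ref{prop:self}, first along a ray of frequencies and then for all frequencies.

\subsection{A fixed ray of frequencies}
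Fix $N\in\R^{m\times d}$, and let $\GG$ be the closure of $N\R^d$ in $\T^m$. This is a subtorus, and each coset $\Gamma$ of $\GG$ carries a normalized Haar measure. For $\psi\in C(\Gamma)$ and $R>0$,
\begin{equation}\label{eq:weyl}
\frac1{|B_R|}\int_{B_R}\psi(\xi+sNy)\,dy\longrightarrow\int_\Gamma\psi\quad\text{as }s\to\infty,\text{ uniformly in }\xi\in\Gamma.
\end{equation}
This is immediate for characters, and follows in general by density.

\begin{prop}\label{prop:ray}
For every $F\in\FF_m$, the limit $\overline F(X,\omega):=\lim_{s\to\infty}F_{sN}(X,\omega)$ exists locally uniformly in $(X,\omega)$, and is constant on the cosets of $\GG$. Moreover, $\overline F\in\FF_m(\alpha,K_N)$ for some constant $K_N$, which may depend on $N$.
\end{prop}

\begin{proof}
The existence of the limit is qualitative homogenization; compare \cite{LS05,CSW05}. We include a proof under our assumptions. It combines the Alexandrov--Bakelman--Pucci estimate, as in \cite{PV82}, with Mazur's lemma, as in \cite{LS10}.

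\smallskip
\emph{Step 1 (From integral bounds to uniform bounds).}
Fix $F$, $X$ and a coset $\Gamma$, and let $V_s:=F_{sN}(X,\cdot)|_\Gamma$. Let $g=\sum_nt_nV_{s_n}$ be a finite convex combination, and let $c\in\R$. We claim that
\begin{equation}\label{eq:abp-up}
\limsup_{s\to\infty}\max_\Gamma V_s\le c+C\|(g-c)_+\|_{L^d(\Gamma)}.
\end{equation}
For $\xi\in\Gamma$, let $\chi(x):=\sum_nt_ns_n^2V_{s_n}(\xi+Nx)$. This function is bounded independently of $\xi$ and $s$. By convexity and \eqref{eq:corrector}, $F(X+D^2\chi,\xi+Nx)\le g(\xi+Nx)$. By \ref{F0}, the bounded function $z(y):=V_s(\xi+sNy)-c-s^{-2}\chi(sy)$ then satisfies
\[
z-\PP^+(D^2z)\le(g-c)_+(\xi+sNy)+s^{-2}\|\chi\|_\infty\quad\text{in }\R^d.
\]
Lemma~\ref{lem:abp} and \eqref{eq:weyl} give \eqref{eq:abp-up}.

If $g=V_{s_0}$ is a single term, the equation for $\chi$ holds with equality. The same argument then applies to $-z$, and gives
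\begin{equation}\label{eq:abp-down}
\liminf_{s\to\infty}\min_\Gamma V_s\ge c-C\|V_{s_0}-c\|_{L^d(\Gamma)}.
\end{equation}

\smallskip
\emph{Step 2 (Convergence on one coset).}
Choose $s_n\to\infty$ such that $V_{s_n}$ converges weakly in $L^2(\Gamma)$. By \eqref{eq:leaf},
\[
|V_s(\xi+Nx)-V_s(\xi)|\le C(1+|X|)|x/s|^\beta.
\]
The weak limit is therefore invariant under $N\R^d$, hence under $\GG$, and equals a constant $c$. By Mazur's lemma, convex combinations of the $V_{s_n}$ converge to $c$ in $L^2(\Gamma)$. Being uniformly bounded, they also converge in $L^d(\Gamma)$. Thus \eqref{eq:abp-up} gives $\limsup_s\max V_s\le c$.

Since $\int_\Gamma V_{s_n}\to c$, it follows that $V_{s_n}\to c$ in $L^1(\Gamma)$, and so in $L^d(\Gamma)$. By \eqref{eq:abp-down}, $V_s\to c$ uniformly on $\Gamma$. This defines $\overline F$.

\smallskip
\emph{Step 3 (Varying the data).}
We claim that
\begin{equation}\label{eq:joint}
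(F_n)_{s_nN}(X_n,\omega_n)\to\overline F(X,\omega)\quad\text{whenever}\quad(F_n,X_n,\omega_n)\to(F,X,\omega),\ \ s_n\to\infty.
\end{equation}
Let $c:=\overline F(X,\omega)$ and $\delta>0$. By Step 2, there is $s_0$ such that $|F_{s_0N}(X,\cdot)-c|\le\delta$ on $\omega+\GG$. By Lemma~\ref{lem:prop}(ii) and the compactness of $\GG$, we have $|(F_n)_{s_0N}(X_n,\cdot)-c|\le2\delta$ on $\omega_n+\GG$ for large $n$. Lemma~\ref{lem:prop}(iv) now gives \eqref{eq:joint}. In particular, $F_{sN}\to\overline F$ locally uniformly.

\smallskip
\emph{Step 4 (H\"older continuity).}
The hypothesis of Proposition~\ref{prop:self} holds for $\mathcal M=\{sN:s>0\}$. Otherwise, there would be $F_n\to F$, $X_n\to X$, $s_n>0$ and two sequences $\omega_n,\omega_n'\to\omega$ such that
\[
\big|(F_n)_{s_nN}(X_n,\omega_n)-(F_n)_{s_nN}(X_n,\omega_n')\big|
\]
stays bounded away from zero. This contradicts Lemma~\ref{lem:prop}(ii) if $(s_n)$ has a bounded subsequence, and \eqref{eq:joint} if $s_n\to\infty$.

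Hence $h(F,sN)$ is bounded independently of $s$. By \eqref{eq:holder-h} and Lemma~\ref{lem:prop}(i), all the operators $F_{sN}$ belong to one class $\FF_m(\alpha,K_N)$. So does their limit.
\end{proof}

\subsection{Induction on the dimension of the torus}

\begin{proof}[Proof of Theorem~\ref{thm:eff}]
By \eqref{eq:holder-h}, it suffices to show that $h$ is bounded on $\FF_m(\alpha,K)\times\R^{m\times d}$. We prove this for all $K$, by induction on $m$. For $m=0$, the solutions of \eqref{eq:cell} are constant. Let $m\ge1$, and assume the result in all lower dimensions.

\smallskip
\emph{Step 1 (Contradiction and normalization).}
Suppose that $h$ is unbounded. By Proposition~\ref{prop:self}, there are $F_j\in\FF_m$, $M_j\in\R^{m\times d}$, $|X_j|\le1$ and $\omega_j,\omega_j'\in\T^m$ such that
\begin{equation}\label{eq:contra}
|\omega_j-\omega_j'|\to0,\qquad\inf_j\big|(F_j)_{M_j}(X_j,\omega_j)-(F_j)_{M_j}(X_j,\omega_j')\big|>0.
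\end{equation}
By Lemma~\ref{lem:prop}(ii), $t_j:=|M_j|\to\infty$. Along a subsequence, $F_j\to F\in\FF_m$ and $N_j:=M_j/t_j\to N$, with $|N|=1$. In the rest of the proof, constants may depend on $N$, but not on $j$, on the phase, or on the parameters $S,b$ below.

\smallskip
\emph{Step 2 (The reduced operator).}
Let $\GG$ and $\overline F$ be associated with $N$ and $F$ as in Proposition~\ref{prop:ray}. Since $N\ne0$, the lattice $\{k\in\Z^m:N^Tk=0\}$ has rank $m'<m$. Let the rows of $\Pi\in\Z^{m'\times m}$ be a basis of this lattice. Then $\Pi N=0$, and $\Pi$ induces a surjection $\T^m\to\T^{m'}$ with kernel $\GG$. We may thus write
\[
\overline F(X,\omega)=\widehat F(X,\Pi\omega).
\]
As $\Pi$ has a linear right inverse $\R^{m'}\to\R^m$, we have $\widehat F\in\FF_{m'}(\alpha,K')$ for some $K'$. The induction hypothesis therefore applies to $\widehat F$. We claim that
\begin{equation}\label{eq:reduce}
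\sup_{\omega\in\T^m}\big|(F_j)_{M_j}(X_j,\omega)-\widehat F_{\Pi M_j}(X_j,\Pi\omega)\big|\longrightarrow0\quad\text{as }j\to\infty.
\end{equation}

\smallskip
\emph{Step 3 (Regularity of the reduced solution).}
Fix $j$ and $\omega$, and let $w,\widehat w$ be the bounded solutions of
\[
w=F_j(X_j+D^2w,\omega+M_jx),\qquad\widehat w=\widehat F(X_j+D^2\widehat w,\Pi\omega+\Pi M_jx).
\]
Both are bounded in $C^\beta(\R^d)$. The induction hypothesis gives $\|X_j+D^2\widehat w\|_\infty\le C_3$. Let $L_j:=1+|\Pi M_j|$. Since $\Pi N_j\to0$, we have $L_j/t_j\to0$.

Given $x_0$, let $l$ be the affine function tangent to $\widehat w$ at $x_0$. The function
\[
y\mapsto L_j^2(\widehat w-l)(x_0+y/L_j)+\tfrac12y\cdot X_jy
\]
is bounded by $C$ in $B_1$. It solves an equation of the form \eqref{eq:main} for $\widehat F$, whose frequency has norm at most $1$ and whose right-hand side is bounded in $C^\beta$. By \ref{R3} and the bound on $D^2\widehat w$,
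\begin{equation}\label{eq:slow}
|D^2\widehat w(x)-D^2\widehat w(x')|\le C\big(L_j|x-x'|\big)^\beta\qquad\text{for all }x,x'\in\R^d.
\end{equation}

\smallskip
\emph{Step 4 (Proof of \eqref{eq:reduce}).}
For $S\ge1$, set
\[
s:=S/t_j,\qquad\rho:=S^2/t_j,\qquad e_{j,S}:=\sup_{|Y|\le C_3+1,\ \xi\in\T^m}\big|(F_j)_{SN_j}(Y,\xi)-\widehat F(Y,\Pi\xi)\big|.
\]
Lemma~\ref{lem:prop}(ii) and Proposition~\ref{prop:ray} show that $\lim_{S\to\infty}\limsup_{j\to\infty}e_{j,S}=0$.

For $b\in(0,1)$, let $\hat x$ maximize $w-\widehat w-b\langle x\rangle$ over $\R^d$. We apply Lemma~\ref{lem:touch} to $u:=w+\frac12x\cdot X_jx$ and $\varphi:=\widehat w+\frac12x\cdot X_jx+b\langle x\rangle$. The matrix $Y:=D^2\varphi(\hat x)$ satisfies $|Y|\le C_3+1$, and $sM_j=SN_j$. Write $\sigma:=S^{-2}+(\rho L_j)^\beta+b$. Using \eqref{eq:slow} in the first and third lines, we find $\tilde x\in B_\rho(\hat x)$ such that
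\begin{align*}
w(\tilde x)&\le(F_j)_{SN_j}(Y,\omega+M_j\tilde x)+C\sigma\\
&\le\widehat F(Y,\Pi\omega+\Pi M_j\tilde x)+e_{j,S}+C\sigma\\
&\le\widehat w(\tilde x)+e_{j,S}+C\sigma.
\end{align*}
Passing from $\tilde x$ to $\hat x$ costs at most $C\rho^\beta\le C\sigma$. By the maximality of $\hat x$, letting $b\to0$,
\[
w(0)-\widehat w(0)\le e_{j,S}+CS^{-2}+C\big(S^2L_j/t_j\big)^\beta.
\]
The same bound holds for $\widehat w(0)-w(0)$, by considering a minimum of $w-\widehat w+b\langle x\rangle$. These bounds do not depend on $\omega$. Letting $j\to\infty$ and then $S\to\infty$ proves \eqref{eq:reduce}.

\smallskip
\emph{Step 5 (Conclusion).}
By the induction hypothesis,
\[
\big|\widehat F_{\Pi M_j}(X_j,\Pi\omega_j)-\widehat F_{\Pi M_j}(X_j,\Pi\omega_j')\big|\le C|\omega_j-\omega_j'|^\alpha\longrightarrow0.
\]
Together with \eqref{eq:reduce}, this contradicts \eqref{eq:contra}.
\end{proof}

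\subsection{The final estimate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:eff}, $\varpi_{F,M}(t)\le Ct^\alpha$. The sum $\Sigma$ in Proposition~\ref{prop:apriori} is therefore bounded by a universal constant, and \eqref{eq:C11} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:multi}]
Let $p:\T\to[-1,1]$ be given by $p(\zeta)=4\zeta$ on $[-\frac14,\frac14]$ and $p(\zeta)=2-4\zeta$ on $[\frac14,\frac34]$. Define $Q:\T^d\to\overline{B_1}$ by applying $p$ to each coordinate and then projecting onto $\overline{B_1}$. This map is $4$-Lipschitz, and $Q(x/4)=x$ for $x\in B_1$.

The operator $(X,(\zeta,\omega))\mapsto F(X,Q(\zeta),\omega)$ belongs to $\FF_{d+m}(\alpha,5K)$. We apply Theorem~\ref{thm:main} to it, with phase $(0,\omega)$ and frequency $x\mapsto(x/4,Mx)$. For \eqref{eq:bellman}, take $m=dn$ and $Mx=(x/\eps_1,\dots,x/\eps_n)$.
\end{proof}

\section{Application to rates of convergence in quasi-periodic homogenization}\label{sec:rates}

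\begin{proof}[Proof of Theorem~\ref{thm:rate}]
We write $F_M(X,x,\omega)$ for the discounted effective operator of $F(\cdot,x,\cdot)$, with $x$ frozen.

\smallskip
\emph{Step 1 (The effective operator).}
Since $N$ is ergodic, $\GG=\T^m$. By Proposition~\ref{prop:ray}, $\overline F(X,x)$ exists and does not depend on $\omega$. For any $\omega,\omega'$, there is $z$ with $|z|\le R$ and $|\omega'-\omega-Nz|\le\mathcal D_N(R)$. Theorem~\ref{thm:eff} and \eqref{eq:leaf} thus give
\[
\osc_{\T^m}F_{sN}(X,x,\cdot)\le C(1+|X|)\big(\mathcal D_N(R)^\alpha+(R/s)^\beta\big).
\]
We apply Lemma~\ref{lem:prop}(iv) with $s_0$ equal to this $s$ and $c=F_{sN}(X,x,\omega)$, and let the other length tend to infinity. This yields
\begin{equation}\label{eq:cell-rate}
|F_{sN}(X,x,\omega)-\overline F(X,x)|\le C(1+|X|)\big(\mathcal D_N(R)^\alpha+(R/s)^\beta\big).
\end{equation}
By Lemma~\ref{lem:prop}(iii), \ref{F3} and the Hessian bound of Theorem~\ref{thm:eff}, we also have
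\[
|\overline F(X,x)-\overline F(X,x')|\le C(1+|X|)\,|x-x'|^\alpha.
\]

\smallskip
\emph{Step 2 (The solutions).}
Lemma~\ref{lem:whole} gives the existence and uniqueness of $u$ and $u^\eps$, with
\[
\|u\|_{C^{2,\beta}(\R^d)}+\|u^\eps\|_{C^\beta(\R^d)}\le C.
\]
We apply Corollary~\ref{cor:multi} on every unit ball, with $\beta$ in place of $\alpha$ and $f=u^\eps$. It gives $\|D^2u^\eps\|_{L^\infty(\R^d)}\le C$.

\smallskip
\emph{Step 3 (The rate).}
We may assume $\eps R\le1$, since $u^\eps$ and $u$ are universally bounded. Set $s:=(\eps R)^{2/3}$ and $\rho:=s^{1/2}$. For $b\in(0,1)$, let $\hat x$ maximize $u^\eps-u-b\langle x\rangle$. We apply Lemma~\ref{lem:touch} to the frozen operator $F(\cdot,\hat x,\cdot)$, with $M=N/\eps$ and $\varphi=u+b\langle x\rangle$. Together with \eqref{eq:cell-rate} at the length $s/\eps$, it gives $\tilde x\in B_\rho(\hat x)$ such that
\[
F\big(D^2u^\eps(\tilde x),\hat x,\omega+\tfrac{N\tilde x}\eps\big)\le\overline F(D^2u(\hat x),\hat x)+C\big(\mathcal D_N(R)^\alpha+(\eps R/s)^\beta+s+\rho^\beta+b\big).
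\]
The first term on the right equals $u(\hat x)$. By \ref{F3} and Step 2, the left-hand side is at least $u^\eps(\hat x)-C\rho^\beta$. Since $\eps R/s=\rho=(\eps R)^{1/3}$, letting $b\to0$ gives
\[
u^\eps-u\le C\big(\mathcal D_N(R)^\alpha+(\eps R)^{\beta/3}\big)\quad\text{in }\R^d.
\]
The lower bound is symmetric. This proves \eqref{eq:rate}.

\smallskip
\emph{Step 4 (Diophantine frequencies).}
Here constants may depend on $c$ and $\tau$. Let $t:=\min\{\mathcal D_N(R),1/2\}$. Some open ball of radius $t$ in $\T^m$ does not meet $N\overline{B_R}$. Let $\psi$ be a standard mollifier supported in this ball, so that $\widehat\psi(0)=1$ and $|\widehat\psi(k)|\le C_l(1+t|k|)^{-l}$ for every $l$. Let $\zeta$ be a fixed smooth probability density supported in $B_1$. Expanding $\psi$ in its Fourier series,
\[
0=\int_{\R^d}\psi(RNz)\zeta(z)\,dz\ge1-C\sum_{k\ne0}\frac{|\widehat\psi(k)|}{R|N^Tk|}\ge1-\frac{C}{R\,t^{m+\tau}}.
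\]
Hence $\mathcal D_N(R)\le Ct\le CR^{-1/(m+\tau)}$. We conclude by taking $R=\eps^{-1/2}$ in \eqref{eq:rate}.
\end{proof}

\appendix
\section{Appendix}

The first lemma plays the role that Dirichlet's approximation theorem plays in \cite{NZ24}. Its proof is a volume packing argument.

\begin{lema}\label{lem:count}
There is a constant $C_m$, depending only on $m$, such that for all $M\in\R^{m\times d}$ and $t\in(0,1/2]$,
\[
\#\{k\in\Z:\eta_M(2^k)>t\}\le C_m\log(1/t).
\]
\end{lema}

\begin{proof}
By monotonicity, we may assume $t\le1/9$. For $\rho>0$, let $U_\rho\subset\T^m$ be the image of $\{Mz+e:|z|\le\rho,\ |e|\le t^2\}$, and let $V(\rho)$ be its Haar measure. Then $V$ is nondecreasing, and $c_mt^{2m}\le V\le1$. We claim that
\begin{equation}\label{eq:growth}
\eta_M(r)>t\quad\Longrightarrow\quad V(2r)\ge t^{-1/2}\,V(t^2r).
\end{equation}

Let $\rho:=t^2r$, and define on $\T^m$
\[
q(\xi):=\min\big\{\max(|z|/\rho,\ |e|/t^2)\ :\ \xi=Mz+e\ \text{ mod }\Z^m\big\}.
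\]
This function is even, subadditive and continuous, and $U_\rho=\{q\le1\}$. If $\eta_M(r)>t$, there is $y\in\overline{B_r}$ with $q(My)>1/t$. By continuity, the segment $[0,y]$ contains points $y_i$ with $q(My_i)=3i$, for $0\le i\le\lfloor1/(3t)\rfloor$. For $i\ne l$, we have $q(My_i-My_l)\ge3$. The sets $My_i+U_\rho$ are therefore disjoint, and they are contained in $U_{2r}$. There are at least $1/(3t)\ge t^{-1/2}$ of them, which proves \eqref{eq:growth}.

Now let $r_1<\dots<r_p$ satisfy $\eta_M(r_i)>t$ and $t^2r_{i+1}\ge2r_i$. Iterating \eqref{eq:growth} gives $c_mt^{2m-p/2}\le1$, so that $p$ is bounded in terms of $m$. From any finite set of dyadic radii, we obtain such a chain by keeping every $\lceil\log_2(2/t^2)\rceil$-th element. The lemma follows.
\end{proof}

The second lemma is a whole-space form of the Alexandrov--Bakelman--Pucci estimate.

\begin{lema}\label{lem:abp}
Let $R_0:=(2d\Lambda)^{1/2}$. Let $z\in C^2(\R^d)$ be bounded, and let $g\ge0$ be continuous. If $z-\PP^+(D^2z)\le g$ in $\R^d$, then
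\[
\sup_{\R^d}z\le C\sup_{y_0\in\R^d}\|g\|_{L^d(B_{R_0}(y_0))}.
\]
\end{lema}

\begin{proof}
Assume that $S:=\sup z>0$, and choose $y_0$ with $z(y_0)\ge3S/4$. Set
\[
\zeta(y):=z(y)-\frac S2-\frac{S|y-y_0|^2}{2R_0^2}.
\]
Then $\zeta(y_0)\ge S/4$, and the open set $\{\zeta>0\}$ is contained in $B_{R_0}(y_0)$. On this set $z>S/2$, so that
\[
\PP^+(D^2\zeta)\ge z-g-d\Lambda S/R_0^2\ge-g.
\]
The Alexandrov--Bakelman--Pucci estimate \cite[Theorem 9.1]{GT} gives $S/4\le C\|g\|_{L^d(B_{R_0}(y_0))}$.
\end{proof}

\end{document}
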